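\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem, thmtools, thm-restate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=red]{hyperref}
\usepackage[capitalise]{cleveref}

\def\bE{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\cB{\mathcal{B}}
\DeclareMathOperator\Bin{\mathrm{Bin}}
\newcommand{\MAJ}{\mathrm{MAJ}}
\newcommand{\EX}{\mathrm{EXACT}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{open}{Open Problem}

\begin{document}
\title{Tight Bounds for Exact Counting and Superlinear Bounds for Majority on General Branching Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
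Branching programs are the standard non-uniform model for time--space tradeoffs. A classical result of [Alon and Maass, JCSS 1988] and [Babai, Pudl\'ak, R\"odl and Szemer\'edi, TCS 1990] is that an \emph{oblivious} program of width $w$ needs length $\Omega(n\log n/\log w)$ to compute the majority of $n$ bits. For programs that choose their queries adaptively, the resulting bound is trivial once the width reaches $\log n$. To our knowledge, it was not known whether any symmetric function requires superlinear length in size $n\log^2 n$.

We remove the obliviousness assumption. Every deterministic branching program of size $wn$ that computes Majority, or decides whether exactly half of the bits are ones, has length $\Omega(n\log n/\log w)$. For the second problem this is tight up to a constant factor for all $w$ between a constant multiple of $\log^2 n$ and $n$, which determines its time--size tradeoff. The same proof handles all thresholds and all moduli.

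We also prove a lower bound against bounded-error randomized programs: in size $wn$, Majority requires length $\Omega(n\sqrt{\log n/\log w})$. Consequently, Majority can be computed in linear time and size $n^{1+\epsilon}$ for every fixed $\epsilon>0$, but not in linear time and size $n^{1+o(1)}$, even with free random bits.

Both proofs partition the inputs into product sets on which the program is constant. For a program of length $Cn$, a typical factor has density $w^{-O(C)}$, however many variables it contains. Earlier decompositions of general programs allow densities exponentially small in the number of variables, which is too sparse to say anything about Hamming weight.
\end{abstract}

\section{Introduction}

How quickly can one count the ones in a string without having room for the count? A single counter takes $n$ steps and $\log n$ bits. Counting modulo several small primes saves memory, at the price of reading the input once for each prime. It is natural to ask whether this price must be paid, and branching programs are the usual setting for the question. The \emph{length} of a program is the largest number of queries it makes on an input. Its \emph{size} is its number of states, counting the clock as part of the state.

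The first superlinear lower bounds for symmetric functions were proved for programs of constant width \cite{CFL83,Pud84}, and \cite{ABH86} obtained size lower bounds for polylogarithmic width. Then \cite{AM88} and \cite{BPRS90} showed that Majority needs length $\Omega(n\log n)$ in constant width. More generally, it needs length $\Omega(n\log n/\log w)$ in width $w$ if the program is \emph{oblivious}, meaning that the sequence of queried positions does not depend on the input. \cite{BPRS90} also proved an $\Omega(n\log n/\log\log n)$ bound on the size of arbitrary programs for Majority. A different proof of the constant-width bound was found in \cite{LRT22}.

Obliviousness is harmless in constant width, since a program of width $w$ can be made oblivious by multiplying its length by $w$. For $w\ge\log n$, however, this simulation costs more than the lower bound gives. A recent result of \cite{Osi26} applies directly to adaptive programs, and shows that Majority needs $n+\lfloor n/(8w)\rfloor$ queries if the first $n/4$ layers have width at most $w$. This bound is still linear.

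Superlinear time lower bounds for general programs are known for other functions, such as certain quadratic forms \cite{Ajt05,BSSV03}, following \cite{BRS93,BJS01}. They hold up to subexponential size, whereas every symmetric function has a program of length $n$ and size $O(n^2)$. Thus neither line of work excludes a linear-time program of size $n\log^2n$ for a symmetric function. In this paper we exclude such programs, and we determine the tradeoff for Exact Counting.

\subsection{Exact Counting and other symmetric functions}

For a symmetric function $f:\{0,1\}^n\to\{0,1\}$, let $f_k$ be its value on inputs of Hamming weight $k$. For integers $2\le\rho\le k\le n/2$, call the weight $k$ \emph{$\rho$-isolated} if there is no integer $1\le h<\rho$ with $f_{k-h}=f_k=f_{k+h}$. Our first result bounds the length of any program in terms of this parameter. Throughout the paper $w\ge2$ is an integer.

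\begin{restatable}[Tradeoff for symmetric functions]{theorem}{Deterministic}\label{thm:det}
Let $f:\{0,1\}^n\to\{0,1\}$ be a symmetric function with a $\rho$-isolated weight. Every deterministic branching program of size at most $wn$ that computes $f$ has length
\[
\Omega\left(\frac{n\log\rho}{\log w}\right).
\]
\end{restatable}

The theorem puts no restriction on the order of the queries or on how often a variable is read. Let $\MAJ_n(x)=1$ if and only if $|x|\ge n/2$, and let $\EX^n_k(x)=1$ if and only if $|x|=k$. For $\MAJ_n$ we can take $\rho=k=\lfloor n/2\rfloor$, which gives length $\Omega(n\log n/\log w)$. For $\EX^n_k$ and for the threshold $|x|\ge k$ with $k\le n/2$, we can take $\rho=k$. For divisibility of $|x|$ by $q\le n/2$, we can take $\rho=k=q$.

For Exact Counting the bound is matched by counting modulo primes, a construction that goes back to \cite{Lup65}.

\begin{corollary}[Complexity of Exact Counting]\label{cor:exact}
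There is a constant $c_1$ such that for $c_1\log^2n\le w\le n$, the minimum length of a deterministic branching program of size at most $wn$ for $\EX^n_{\lfloor n/2\rfloor}$ is
\[
\Theta\left(\frac{n\log n}{\log w}\right).
\]
\end{corollary}

The matching program is oblivious, so adaptivity saves at most a constant factor for this problem.

\cref{thm:det} can also be stated in terms of width. A layered program of width $w\ge\log n$ and length at most $n\log n$ has size at most $w^2n$. Hence the oblivious bound $\Omega(n\log n/\log w)$ for Majority holds for all programs of width $w\ge \log n$. Equivalently, a deterministic algorithm with random access to its input, a clock, and $s\ge\log\log n$ further bits of memory needs time $\Omega(n\log n/s)$.

\subsection{Randomized programs for Majority}

Randomness makes Exact Counting easy. One pass modulo a random prime among the first $O(\log n)$ primes decides it with bounded error, in length $n$ and size $O(n\log n\log\log n)$. Our second result shows that no comparable saving is possible for Majority.

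\begin{restatable}[Randomized tradeoff for Majority]{theorem}{Randomized}\label{thm:rand}
Every randomized branching program of size at most $wn$ that computes $\MAJ_n$ with error probability at most $\frac13$ on each input has length
\[
\Omega\left(n\sqrt{\frac{\log n}{\log w}}\right).
\]
\end{restatable}

The closest earlier bounds concern the coin problem in the streaming model. Majority requires $\Omega(\log n)$ bits of memory in one pass \cite{BGW20}, and $\Omega((\log n)/p)$ bits in $p$ passes in a fixed order \cite{BGL24}. Those results hold for uniformly random inputs, and they are quantitatively stronger for streaming algorithms. \cref{thm:rand} is a worst-case bound, but it allows arbitrary adaptive access to the input.

Razborov \cite{Raz91} asked whether Majority requires size $n^{1+\Omega(1)}$. Sinha and Thathachar \cite{ST97} answered no, by constructing programs of size $O(n\log^3n)$. Their programs have superlinear length. Our bounds show that the answer becomes yes for programs of linear length.

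\begin{corollary}[Majority in linear time]\label{cor:maj}
Fix a sufficiently large constant $C$ and let $n\to\infty$. Programs of length $Cn$ for $\MAJ_n$ need size $n^{1+\Omega(1/C)}$ if they are deterministic, and size $n^{1+\Omega(1/C^2)}$ if they are randomized with error at most $\frac13$. Size $n^{1+O(1/\sqrt C)}$ is achieved by a deterministic program.
\end{corollary}

The upper bound uses the method of \cite{ST97}, and we include a proof in \cref{sec:upper}. Unlike for Exact Counting, our bounds for Majority do not determine how the exponent depends on $C$.

\begin{open}
Determine the optimal dependence on $C$ in \cref{cor:maj}. In particular, do randomized programs of length $Cn$ need size $n^{1+\Omega(1/C)}$?
\end{open}

\section{Technical overview}

\subsection{Proof overview for the deterministic bound}

Suppose that a program of size $wn$ and length $Cn$ computes $\EX^n_{\lfloor n/2\rfloor}$. We look for two disjoint sets of variables $L_1,L_2$, a setting of all the others, and sets $B_a\subseteq\{0,1\}^{L_a}$ such that the program accepts all of $B_1\times B_2$. Then the strings in $B_1$ must all have the same weight, so $B_1$ has density $O(1/\sqrt{|L_1|})$. It suffices to find such a product with larger density.

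\paragraph{The obstacle.}
Products of this kind are the embedded rectangles of \cite{BJS01,Ajt05,BSSV03}. One cuts the computation into segments, and lets $L_1$ and $L_2$ consist of variables read only in certain segments. We follow this plan. The difficulty is that changing the bits in $L_1$ changes which variables those segments read, and they may start reading $L_2$. Earlier arguments discard the inputs on which this happens. The loss in density can be exponential in the sizes of the two sets, whereas we cannot afford even a factor $\sqrt{|L_1|}$.

\paragraph{Two kinds of separation.}
We cut the nodes of the program, in topological order, into $m=\Theta(w^2)$ blocks. A typical variable is \emph{read} in $O(C)$ blocks on a given input, and it \emph{labels a node} in only $O(w)$ blocks. We use both facts.

Choose two sets $Q_1,Q_2$ of $O(C)$ blocks each, and reveal every bit that the computation reads elsewhere. This part of the computation is now frozen, so the variables it could have read do not matter. Let $L_1$ consist of the unrevealed variables that label a node in $Q_1$ and no node in $Q_2$, and define $L_2$ symmetrically. The blocks in $Q_1$ cannot read $L_2$ on any input. This syntactic requirement is cheap, because a variable with $O(w)$ nodes usually misses a given set $Q_2$ when there are $\Theta(w^2)$ blocks. We obtain sets $L_1,L_2$ of size $n/w^{O(C)}$.

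\paragraph{Resuming the computation.}
To keep the rest of the computation frozen, we must specify where it resumes after each chosen block. Naming an arbitrary node would cost about $\log n$ bits, which is too much. Instead we mark $O(w)$ random nodes in each block, and resume at the last marked node that the path visits there. This costs $O(\log w)$ bits per chosen block and reveals few additional variables. Hence $B_1$ and $B_2$ typically have density $w^{-O(C)}$, and we conclude that $w^{O(C)}\ge n$.

\subsection{Proof overview for the randomized bound}

Two factors are not enough here, since two players can compare their weights with very little randomized communication. We therefore use $w^{O(C)}\log n$ factors. We choose their blocks independently of the input, so that the resulting products form a partition of the cube.

The weight distribution of a dense factor has noticeable overlap with a short shift of itself. Many factors share the same shift $h$. As in the classical Bernoulli decomposition \cite{Min73,McD80}, the total weight then contains $h$ times a binomial random variable. So a typical product that has mass just below the threshold has comparable mass just above it, and the program errs on one of the two.

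Using this many factors forces $m=w^{O(C)}\log n$, and each factor has about $n/m^{O(C)}$ variables. This is the source of the square root in \cref{thm:rand}.

\section{Preliminaries}

A \emph{branching program} on $n$ variables is a finite directed acyclic graph with a start node. Each sink is labeled by an output bit. Every other node is a \emph{query node}: it is labeled by a variable and has two outgoing edges, one for each value of that variable. An input $x$ determines a \emph{path} from the start node to a sink. The \emph{size} is the number of query nodes, and the \emph{length} is the maximum number of query nodes on the path of an input. A \emph{randomized} program is a probability distribution over programs, and its size and length are the maxima over the support. In particular, random bits are free.

We write $\log$ for the binary logarithm and $\ln$ for the natural one. All implicit constants are absolute.

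\begin{definition}[Normal form]
Let $w,C\ge2$ be integers. A \emph{$(w,C)$-program} is a deterministic program of size at most $wn$ and length at most $Cn$ that reads every variable on every input.
\end{definition}

Prepending a chain that reads each variable once turns a program of size at most $wn$ and length $T$ into a $(w+1,\lceil T/n\rceil+1)$-program. When $T=\Omega(n)$, this changes $\log w$ and $T/n$ only by constant factors.

\begin{lemma}\label{lem:binomial}
The binomial distribution satisfies the following.
\begin{enumerate}[label=(\roman*)]
\item For $0<p\le\frac12$, each value of $\Bin(N,p)$ has probability $O(1/\sqrt{Np})$. For $p=\frac12$ this probability is at most $1/\sqrt N$.
\item For $1\le k\le n/2$, we have $\bP(\Bin(n,k/n)=k)=\Omega(1/\sqrt k)$. Also $\bP(\Bin(n,\frac12)=\lceil n/2\rceil-1)=\Omega(1/\sqrt n)$.
\item Suppose that each value of a binomial variable $Z$ has probability at most $\sigma$, and that distinct elements of a set $A$ of integers differ by at least $\rho$. Then $\bP(Z\in A)\le 1/\rho+2\sigma$.
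\end{enumerate}
\end{lemma}
\begin{proof}
The first two items follow from Stirling's formula. For the third, fix a mode $z_0$ of $Z$. Consider any $a\in A$ with $a\ge z_0$, other than the smallest such element. By unimodality, $\bP(Z=a)\le\frac1\rho\bP(a-\rho<Z\le a)$. These intervals are disjoint and lie to the right of $z_0$. The elements below $z_0$ are handled symmetrically, and the two omitted elements contribute at most $2\sigma$.
\end{proof}

\section{Partitioning the inputs into dense boxes}\label{sec:boxes}

This section contains the construction used in both lower bounds. Fix a $(w,C)$-program and an integer $1\le m\le n/64$, and define
\begin{equation}\label{eq:parameters}
d=8C,\qquad D=128w,\qquad K=(D+1)^d,\qquad \ell=\frac{n}{16m^d}.
\end{equation}
Note that $K=w^{O(C)}$.

\subsection{Blocks and exits}

List the query nodes in topological order, and cut the list into $m$ nonempty consecutive \emph{blocks}. We make the blocks as equal as possible, so each has at most $s=\lceil wn/m\rceil\le2wn/m$ nodes. A path meets the blocks in order. Its nodes in any one block form a contiguous, possibly empty, \emph{stretch}.

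\begin{definition}[Exits and bodies]
A \emph{marking} selects at most $D$ nodes in each block. Given a marking, the \emph{exit} of an input $x$ in a block is the last marked node of its stretch, or $\bot$ if the stretch has no marked node. The \emph{body} is the part of the stretch strictly before the exit, and it is empty if the exit is $\bot$. We call $x$ \emph{tame} if at most $n/8$ query nodes of its path lie outside bodies.
\end{definition}

A \emph{random marking} draws $D$ nodes from each block, uniformly and independently.

\begin{lemma}\label{lem:tame}
Every input is tame with probability at least $\frac34$ over a random marking.
\end{lemma}
\begin{proof}
A node that is followed by $i$ further nodes of its stretch lies outside the body exactly when none of those $i$ nodes is marked. This has probability at most $e^{-iD/s}$. Summing over $i\ge0$ and over the blocks, the expected number of query nodes of the path outside bodies is at most
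\[
m\left(1+\frac sD\right)\le m+\frac{2wn}{D}\le\frac n{32}.
\]
The claim follows by Markov's inequality.
\end{proof}

\subsection{The partition}

Fix a marking, and fix sets $Q_1,\ldots,Q_t$ of at most $d$ blocks each. These sets need not be disjoint. A block in their union is \emph{special}. For $a\in[t]$, let $V_a$ be the set of variables that label a node in some block of $Q_a$, and label no node in any block of $Q_b$ for $b\ne a$. The sets $V_a$ are disjoint and do not depend on the input.

\begin{definition}[Boxes]\label{def:box}
A node on the path of $x$ is \emph{exposed} unless it lies in the body of a special block. For $a\in[t]$, make the following definitions.
\begin{enumerate}[label=(\roman*)]
\item $L_a(x)$ is the set of variables in $V_a$ that are not read at an exposed node.
\item $B_a(x)$ is the set of $u\in\{0,1\}^{L_a(x)}$ with the following property. Replace the bits of $x$ in $L_a(x)$ by $u$, and take any block of $Q_a$ in which $x$ has a nonempty body. Then the computation on the modified input, started at the first node of that body, passes through the exit of $x$ in that block.
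\end{enumerate}
The \emph{box} $\cB(x)$ consists of all $y$ that agree with $x$ outside $\bigcup_aL_a(x)$ and satisfy $y_{L_a(x)}\in B_a(x)$ for every $a$.
\end{definition}

\begin{lemma}[Partition]\label{lem:partition}
The boxes partition $\{0,1\}^n$. The output of the program and the sets $L_a(x)$, $B_a(x)$ are constant on each box.
\end{lemma}
\begin{proof}
Clearly $x\in\cB(x)$. Let $y\in\cB(x)$. We show by induction over the blocks that $x$ and $y$ have the same exposed nodes, and the same exits in special blocks.

A variable read at an exposed node of $x$ lies outside $\bigcup_aL_a(x)$. So whenever $y$ is at such a node, it takes the same edge as $x$. This handles every block that is not special, and every special block in which the body of $x$ is empty.

Now suppose both paths enter a block of $Q_a$ at the same node, and that the body of $x$ there is nonempty. No node of this block is labeled by a variable of $V_b$ with $b\ne a$. Inside the block, $y$ therefore behaves like $x$ with its bits in $L_a(x)$ replaced by $y_{L_a(x)}$. Since $y_{L_a(x)}\in B_a(x)$, the path of $y$ passes through the exit of $x$. From there it follows exposed nodes of $x$, so it meets no further marked node in the block. Thus the two exits agree, which completes the induction.

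It follows that $x$ and $y$ reach the same sink and that $L_a(y)=L_a(x)$. The set $B_a(x)$ is determined by $L_a(x)$, the first nodes and exits of the stretches in $Q_a$, and the bits outside $\bigcup_bL_b(x)$. These data are the same for $y$. Hence $B_a(y)=B_a(x)$ and $\cB(y)=\cB(x)$.
\end{proof}

Let $\mu$ be a product distribution on $\{0,1\}^n$ with full support. Let $\delta_a(x)$ be the measure of $B_a(x)$ under the marginal of $\mu$ on $L_a(x)$. The next lemma bounds these densities independently of the sizes of the sets $L_a(x)$.

\begin{lemma}[Density]\label{lem:density}
For every $A\subseteq[t]$,
\[
\bE_{x\sim\mu}\left[\prod_{a\in A}\frac1{\delta_a(x)}\right]\le K^{|A|}.
\]
\end{lemma}
\begin{proof}
Let $Q_A=\bigcup_{a\in A}Q_a$. There are at most $K^{|A|}$ possibilities for the vector of exits in the blocks of $Q_A$. Fix one such vector $e$. We show that the inputs with exit vector $e$ contribute at most $1$ to the expectation.

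Consider the following decision tree. It simulates the program, except that on first entering a block of $Q_A$ whose entry in $e$ is not $\bot$, it jumps to that node without making a query. After reaching a sink, it queries all remaining variables outside $\bigcup_{a\in A}V_a$.

Suppose that $x$ has exit vector $e$. The simulation visits the exposed nodes of $x$, together with the bodies of the special blocks outside $Q_A$. These bodies read no variable of $V_a$ for $a\in A$. So the variables left unqueried are exactly $\bigcup_{a\in A}L_a(x)$.

The leaf reached by $x$ therefore determines $L_a(x)$ for $a\in A$, the values of all other variables, and the first nodes of the stretches in $Q_A$. Together with $e$, it determines $B_a(x)$ for $a\in A$. Thus all inputs with exit vector $e$ that reach this leaf lie in one set $\prod_{a\in A}B_a$. Conditioned on the leaf, the unqueried variables are still independent with their original distributions, so this set has conditional measure $\prod_{a\in A}\delta_a$. The contribution of these inputs is at most the measure of the leaf. Summing over the leaves proves the claim.
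\end{proof}

\subsection{Making the sets \texorpdfstring{$L_a$}{La} large}

Fix a marking and an input $x$. The \emph{pattern} of a variable is the set of blocks in which it is read on $x$. It is nonempty by the normal form. Call a variable \emph{light} if it labels at most $8w$ nodes of the program. Call it \emph{clean} for $x$ if it is light, is read at most $d$ times, and is read only in bodies. The \emph{class} of a clean variable is the set of clean variables with the same pattern. A clean variable is \emph{good} for $x$ if its class has at least $2\ell$ elements.

\begin{lemma}\label{lem:good}
If $x$ is tame, then at least $n/2$ variables are good for $x$.
\end{lemma}
\begin{proof}
By the size bound, at most $n/8$ variables are not light. By the length bound, at most $n/8$ are read more than $d=8C$ times. By tameness, at most $n/8$ are read outside bodies. There are at most $m^d$ nonempty sets of at most $d$ blocks, so at most $2\ell m^d=n/8$ clean variables are not good.
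\end{proof}

\begin{lemma}\label{lem:large}
Suppose that $Q_a$ is the pattern of a variable $v$ that is good for $x$. If at least half of the variables in the class of $v$ label no node in $\bigcup_{b\ne a}Q_b$, then $|L_a(x)|\ge\ell$.
\end{lemma}
\begin{proof}
Each of these variables lies in $V_a$. It is read only in bodies of blocks of $Q_a$, so it lies in $L_a(x)$.
\end{proof}

\section{Deterministic programs}

We now prove our first theorem, restated here.

\Deterministic*

Let $k$ be a $\rho$-isolated weight. Since $\rho\ge2$, the function is not constant, so $f_i\ne f_{i+1}$ for some $i$. An adversary that answers one to the first $i$ distinct queries and zero afterwards forces $n$ queries. Hence the length is at least $n$, and we may pass to the normal form. It suffices to show that a $(w,C)$-program for $f$ satisfies $\rho\le w^{O(C)}$.

We apply \cref{sec:boxes} with $t=2$ and $m=256w^2$. If $m>n/64$, then $\rho\le n\le2^{14}w^2$ and we are done, so assume $m\le n/64$. Call a box \emph{large} if $|L_1|\ge \ell$ and $|L_2|\ge\ell$.

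\begin{lemma}\label{lem:two}
There are a marking and sets $Q_1,Q_2$ such that at least a $\frac34m^{-2d}$ fraction of the inputs of weight $k$ lie in large boxes.
\end{lemma}
\begin{proof}
By \cref{lem:tame}, we can fix a marking for which at least $\frac34$ of the inputs of weight $k$ are tame. Let $x$ be tame. Draw $v_1,v_2$ independently and uniformly from the variables that are good for $x$, and let $Q_1,Q_2$ be their patterns.

At most $s$ variables label a node in a given block. By \cref{lem:good}, that block lies in $Q_2$ with probability at most $2s/n\le4w/m$. A light variable therefore labels a node in $Q_2$ with probability at most $32w^2/m=\frac18$. By Markov's inequality, this happens to more than half of the class of $v_1$ with probability at most $\frac14$. The same holds with the two indices exchanged.

By \cref{lem:large}, some pair of patterns puts $x$ in a large box. There are at most $m^{2d}$ pairs, so one of them works for an $m^{-2d}$ fraction of the tame inputs of weight $k$.
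\end{proof}

Fix these choices, and let $\mu$ be the distribution in which each bit is one independently with probability $k/n$. On a set of at least $\ell$ variables, the weight takes any given value with probability at most
\[
\sigma=O\left(\sqrt{\frac{n}{\ell k}}\right)=O\left(\sqrt{\frac{m^d}{k}}\right),
\]
by \cref{lem:binomial}(i). For a box $\cB$, let $\overline\cB$ be the subcube obtained by allowing arbitrary values on $L_1\cup L_2$. Thus $\mu(\cB)=\delta_1\delta_2\,\mu(\overline\cB)$.

\begin{lemma}\label{lem:slice}
Every large box $\cB$ satisfies
\[
\mu(\{x\in\cB:|x|=k\})\le\sigma\left(\frac1\rho+2\sigma\right)\mu(\overline\cB).
\]
\end{lemma}
\begin{proof}
Let $A$ be the set of values of $|x_{L_1}|$ over all $x\in\cB$ of weight $k$. Suppose that two such inputs $x,y$ satisfy $|x_{L_1}|-|y_{L_1}|=h\ge1$. Exchanging their bits in $L_1$ gives two inputs in $\cB$, of weights $k-h$ and $k+h$. By \cref{lem:partition} we have $f_{k-h}=f_k=f_{k+h}$, and hence $h\ge\rho$.

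Conditioned on $\overline\cB$, the weights on $L_1$ and $L_2$ are independent binomials. The first lies in $A$ with probability at most $1/\rho+2\sigma$, by \cref{lem:binomial}(iii). Given the first, the second makes the total weight equal to $k$ with probability at most $\sigma$.
\end{proof}

\begin{proof}[Proof of \cref{thm:det}]
We have
\begin{align*}
\frac34m^{-2d}\,\mu(\{x:|x|=k\})
&\le\sigma\left(\frac1\rho+2\sigma\right)\sum_{\cB}\mu(\overline\cB)\\
&=\sigma\left(\frac1\rho+2\sigma\right)\bE_{x\sim\mu}\left[\frac1{\delta_1(x)\delta_2(x)}\right]\\
&\le\sigma\left(\frac1\rho+2\sigma\right)K^2.
\end{align*}
The first step combines \cref{lem:two,lem:slice}, using that $\mu$ is uniform on the inputs of weight $k$. The second holds because the boxes form a partition. The third is \cref{lem:density}.

By \cref{lem:binomial}(ii), the left side is $\Omega(m^{-2d}/\sqrt k)$. Substituting the bound on $\sigma$ and using $\rho\le k$, we get
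\[
\Omega(1)\le K^2m^{5d/2}\left(\frac1\rho+\frac{m^{d/2}}{\sqrt k}\right)\le\frac{2K^2m^{3d}}{\sqrt\rho}.
\]
Since $K$ and $m^d$ are both $w^{O(C)}$, this gives $\rho\le w^{O(C)}$.
\end{proof}

\section{Randomized programs}

This section proves our second theorem.

\Randomized*

\subsection{Hard distribution}

Given $w$ and $C$, let $d$ and $K$ be as in \cref{eq:parameters}, and set
\begin{equation}\label{eq:rand-parameters}
\begin{gathered}
\gamma=\frac1{2(8w)^d},\qquad \eta=\frac{\gamma}{24K},\qquad H=\frac{16}{\eta^2},\\
J=1024H^4\lceil\ln n\rceil,\qquad t=\frac{4J}{\gamma},\qquad m=3200\,tw^2.
\end{gathered}
\end{equation}
The numbers $H,J,t,m$ are integers. We have $H=w^{O(C)}$ and $m=w^{O(C)}\log n$.

Let $\theta=\lceil n/2\rceil$, and consider the integer intervals $I^-=[\theta-H,\theta)$ and $I^+=[\theta,\theta+2H)$. The \emph{hard distribution} is uniform over the inputs whose weight lies in $I^-\cup I^+$. It depends only on $n$, $w$ and $C$.

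\begin{proposition}\label{prop:hard}
Let $n$ be larger than a suitable absolute constant, and suppose that $n\ge64Hm^d$. Then every $(w,C)$-program disagrees with $\MAJ_n$ with probability at least $\frac1{20}$ under the hard distribution.
\end{proposition}

\begin{proof}[Proof of \cref{thm:rand}]
The randomized query complexity of Majority is $\Omega(n)$, by the block sensitivity bound \cite{Nis91}. This settles bounded $n$, and allows us to pass to the normal form. A majority vote over a constant number of independent runs reduces the error to $\frac1{25}$, and multiplies size and length by constants. We obtain a distribution over $(w',C)$-programs with $\log w'=O(\log w)$, where $Cn$ is at most a constant times the original length.

By averaging, one of these programs has error at most $\frac1{25}$ under the hard distribution for $(w',C)$. \cref{prop:hard} then implies $n<64Hm^d$, and so
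\[
\log n=O(C^2\log w+C\log\log n).
\]
Hence $C=\Omega(\sqrt{\log n/\log w})$ or $C=\Omega(\log n/\log\log n)$, and the second alternative implies the first.
\end{proof}

It remains to prove \cref{prop:hard}. Its hypothesis says that $\ell\ge4H$, and it also gives $m\le n/64$. We apply \cref{sec:boxes} with $\mu$ uniform on $\{0,1\}^n$. Let $X\sim\mu$, and write
\[
\alpha=\bP(|X|\in I^-).
\]
By \cref{lem:binomial}(ii), we have $\alpha=\Omega(1/\sqrt n)$.

\subsection{Choosing the blocks}

Call a box \emph{rich} if at least $J$ indices $a$ satisfy both $|L_a|\ge\ell$ and $\delta_a\ge\eta$.

\begin{lemma}\label{lem:rich}
There are a marking and sets $Q_1,\ldots,Q_t$ such that
\[
\bP(\cB(X)\text{ is rich and }|X|\in I^-)\ge\frac23\alpha-n^{-2}.
\]
\end{lemma}
\begin{proof}
Take a random marking, and choose the sets $Q_a$ independently as follows. Draw a uniformly random variable $v_a$. If it is not light, put $Q_a=\emptyset$. Otherwise draw $d$ of the nodes labeled by $v_a$, uniformly with replacement, and let $Q_a$ be the set of their blocks.

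\paragraph{Step 1: many sets $L_a$ are large.}
Fix an input $x$ and a marking for which it is tame. Say that $a$ \emph{succeeds} if $v_a$ is good for $x$ and $Q_a$ is its pattern. A good variable is read at no more than $d$ of its at most $8w$ nodes. So by \cref{lem:good}, each index succeeds with probability at least $\gamma$. The number of successes is binomial with mean $\lambda\ge\gamma t=4J$. By Chebyshev's inequality, it is below $3\lambda/4$ with probability at most $16/\lambda\le\frac1{20}$.

Condition on a successful choice of $(v_a,Q_a)$. For $b\ne a$, a given block lies in $Q_b$ with probability at most $s/n\le2w/m$. Hence a light variable labels a node in $\bigcup_{b\ne a}Q_b$ with probability at most $16tw^2/m=\frac1{200}$. By Markov's inequality and \cref{lem:large}, we have $|L_a(x)|<\ell$ with conditional probability at most $\frac1{100}$.

The expected number of successful indices with $|L_a(x)|<\ell$ is thus at most $\lambda/100$. There are $\lambda/4$ or more of them with probability at most $\frac1{25}$. So with probability at least $0.9$, at least $\lambda/2\ge2J$ indices satisfy $|L_a(x)|\ge\ell$.

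By \cref{lem:tame}, this conclusion holds for each $x$ with probability at least $0.75\cdot0.9>\frac23$ over all the choices. Fix choices for which it holds on at least $\frac23$ of the inputs with weight in $I^-$.

\paragraph{Step 2: few sets $B_a$ are sparse.}
Let $A\subseteq[t]$ have size $J$. By \cref{lem:density} and Markov's inequality, the probability that $\delta_a(X)<\eta$ for all $a\in A$ is at most $(K\eta)^J$. So the probability that $J$ or more indices satisfy $\delta_a(X)<\eta$ is at most
\[
\binom tJ(K\eta)^J\le\left(\frac{4eK\eta}{\gamma}\right)^J\le2^{-J}\le n^{-2}.
\]
Outside this event, every input covered by Step 1 lies in a rich box.
\end{proof}

\subsection{The weight inside a rich box}

\begin{lemma}[Overlap with a shift]\label{lem:overlap}
Let $L\ge4H$, and let $B\subseteq\{0,1\}^L$ have density at least $\eta$. Let $\pi$ be the distribution of the weight of a uniform element of $B$. Then some integer $1\le h\le H$ satisfies
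\[
\sum_u\min\{\pi(u),\pi(u+h)\}\ge\frac1{2H}.
\]
\end{lemma}
\begin{proof}
Pointwise, $\pi$ is at most $1/\eta$ times the distribution $\Bin(L,\frac12)$. So $\pi(u)\le1/(\eta\sqrt L)$ for all $u$. By Chebyshev's inequality, $\pi$ has mass at least $\frac34$ on the range $|u-L/2|\le\sqrt{L/\eta}$.

Cut this range into at most $2\sqrt{L/\eta}/H+1$ intervals, each containing at most $H$ integers. In each interval choose a \emph{peak} that maximizes $\pi$. The total mass of the peaks is at most
\[
\frac{2}{H\eta^{3/2}}+\frac1{\eta\sqrt L}\le\frac18+\frac18.
\]
The other points of the range therefore have total mass at least $\frac12$. Each such point $u$ is within distance $H$ of its peak $u^*$, and $\pi(u)=\min\{\pi(u),\pi(u^*)\}$. The pairs $\{u,u^*\}$ are distinct, so the sums in the statement add up to at least $\frac12$ over $h=1,\ldots,H$.
\end{proof}

\begin{lemma}[Smoothness]\label{lem:smooth}
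Let $Y$ be uniform on a rich box. There is an integer $H\le h'<2H$ such that every set $I$ of integers satisfies
\[
\bP(|Y|\in I+h')\ge\frac12\bP(|Y|\in I)-n^{-2}.
\]
\end{lemma}
\begin{proof}
The strings $Y_{L_a}$ are independent, and each is uniform on $B_a$. Since $\ell\ge4H$, \cref{lem:overlap} applies to at least $J$ indices. Choose $J/H$ of them that have the same shift $h$.

For one of these indices, let $\pi$ be the distribution of $|Y_{L_a}|$. Choose a function $\nu$ of total mass $1/(2H)$ with $0\le\nu(u)\le\min\{\pi(u),\pi(u+h)\}$. Then $\frac12(\nu(u)+\nu(u-h))\le\pi(u)$ for all $u$. We can therefore sample $|Y_{L_a}|$ as follows. With probability $1/(2H)$, draw $u$ proportionally to $\nu$ and add $h$ times an independent fair bit. Otherwise, draw from the remaining mass of $\pi$.

Let $N$ be the number of fair bits used over all the chosen indices. It is binomial with mean $J/(2H^2)\ge512H^2\ln n$. By the Chernoff bound, $N\ge256H^2\ln n$ except with probability $n^{-2}$. Condition on all the randomness other than the values of the fair bits, and suppose that this inequality holds. Then $|Y|=U+hZ$, where $U$ is fixed and $Z\sim\Bin(N,\frac12)$.

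Put $\Delta=N/(8H)$, so that $\Delta\ge2H$. For $0\le i\le N/2+\Delta-1$,
\[
\frac{\bP(Z=i+1)}{\bP(Z=i)}=\frac{N-i}{i+1}\ge1-\frac{4\Delta}N=1-\frac1{2H}.
\]
Let $g=\lceil H/h\rceil\le H$ and $h'=gh$. Then $H\le h'<2H$, and
\[
\bP(Z=i+g)\ge\frac12\bP(Z=i)\qquad\text{for all }0\le i\le\frac N2+\frac\Delta2.
\]
By Hoeffding's inequality, $Z$ exceeds this range with probability at most $\exp(-N/(128H^2))\le n^{-2}$. Averaging over the conditioning gives
\[
\bP(|Y|\in I+h')\ge\frac12\left(\bP(|Y|\in I)-2n^{-2}\right).\qedhere
\]
\end{proof}

\subsection{The error probability}

\begin{proof}[Proof of \cref{prop:hard}]
Fix the choices from \cref{lem:rich}, and let $\cB$ be a rich box. The program is constant on $\cB$. If it outputs $1$, it errs on all inputs of $\cB$ with weight in $I^-$. If it outputs $0$, it errs on all inputs of $\cB$ with weight in $I^-+h'\subseteq I^+$, where $h'$ comes from \cref{lem:smooth}. In both cases, the errors in $\cB$ with weight in $I^-\cup I^+$ have measure at least
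\[
\frac12\bP(X\in\cB\text{ and }|X|\in I^-)-n^{-2}\,\bP(X\in\cB).
\]
We sum over the rich boxes and apply \cref{lem:rich}. The errors with weight in $I^-\cup I^+$ have measure at least $\alpha/3-2n^{-2}$, which is at least $\alpha/4$ for large $n$.

By symmetry and unimodality of the binomial distribution,
\[
\bP(|X|=\theta+i)\le2\,\bP(|X|=\theta-1-\lfloor i/2\rfloor)\qquad\text{for all }i\ge0.
\]
Thus $\bP(|X|\in I^+)\le4\alpha$, and the support of the hard distribution has measure at most $5\alpha$. The error probability under the hard distribution is therefore at least $\frac1{20}$.
\end{proof}

\section{Upper bounds}\label{sec:upper}

The constructions in this section follow \cite{Lup65,ST97}. We include them to obtain the stated dependence on $w$. Both use the consequence of the prime number theorem that the primes in $(P/2,P]$ have product $2^{\Omega(P)}$ for large $P$.

\begin{proposition}[Exact Counting]\label{prop:upper-exact}
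There is a constant $c_1$ such that for $c_1\log^2n\le w\le n$ and $0\le k\le n$, the function $\EX^n_k$ has an oblivious program of size at most $wn$ and length $O(n\log n/\log w)$.
\end{proposition}
\begin{proof}
Let $P=w/(2\log n)$. For large $c_1$ we have $P/2\ge\sqrt w$, and the primes in $(P/2,P]$ have product greater than $n$. Take as few of them as needed for the product to exceed $n$. Their number satisfies $r\le1+2\log n/\log w\le2\log n$.

For each chosen prime $p$, make one pass that computes $|x|\bmod p$, and reject unless $|x|\equiv k\pmod p$. By the Chinese remainder theorem, all tests pass exactly when $|x|=k$. The length is $rn$, and the size is at most $rPn\le wn$.
\end{proof}

\begin{proposition}[Majority]\label{prop:upper-maj}
For large $n$ and $\log^7n\le w\le n$, the function $\MAJ_n$ has an oblivious program of size at most $wn$ and length $O(n\log^2n/\log^2w)$.
\end{proposition}
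\begin{proof}
Let $P=w^{1/4}$. Choose $r=O(\log n/\log w)$ distinct primes $p_1,\ldots,p_r\in(P/2,P]$ with product at least $4n$. Put $M_j=p_1\cdots p_j$ and $y=|x|-\lceil n/2\rceil$. We must decide whether $y\ge0$. The program runs rounds $j=r,r-1,\ldots,1$, and maintains that $|y|\le M_j/4$ at the start of round $j$.

For round $j$, choose integers $b_1,\ldots,b_j$ with $1/M_j\equiv\sum_{i\le j}b_i/p_i\pmod1$. Then
\[
\frac y{M_j}\equiv\sum_{i\le j}\frac{b_i\,(y\bmod p_i)}{p_i}\pmod 1.
\]
The program computes each term in one pass, rounds it to a multiple of $1/R$ with $R=16r\lceil P\rceil$, and adds it to an accumulator modulo $1$. Since $|y/M_j|\le\frac14$, the result $z\in[-\frac12,\frac12)$ is within $1/(16P)$ of $y/M_j$.

If $|z|>1/(8P)$, then $y$ has the sign of $z$, and the program answers. Otherwise $|y|\le3M_j/(16P)\le M_{j-1}/4$, and it continues. If no round answers, then $y=0$ and the program accepts. There are at most $r^2$ passes, each of width at most $PR$. The size is $O(r^3P^2n)$, which is at most $wn$ for large $n$.
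\end{proof}

\cref{cor:exact} follows from \cref{thm:det} and \cref{prop:upper-exact}. The lower bounds in \cref{cor:maj} follow from \cref{thm:det,thm:rand}. Its upper bound is \cref{prop:upper-maj} with $w=n^{\Theta(1/\sqrt C)}$.

\end{document}
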